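\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{a4wide}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pn}[2]{\big\|#1\big\|_{(#2)}}
\newcommand{\one}{\mathbf 1_{\{t\le\tau\}}}
\newcommand{\Cov}{\operatorname{Cov}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}

\title[Point Vortices on Polynomial Time Scales]{The Mean-Field Limit for Point Vortices near Stable\\ Euler Flows on Polynomial Time Scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ identical point vortices in a bounded planar domain, drawn independently from a smooth positive steady solution of the Euler equation. Gronwall estimates justify the mean-field description up to times of order $\log N$. We prove that it remains valid, at essentially the sampling rate $N^{-1/2}$, up to times that are a power of $N$ if and only if the linearized Euler equation has at most polynomial growth. In particular, this holds for flows satisfying either of Arnold's stability conditions. The interaction is not regularized, and the flow need not have any symmetry. On the same time scales we identify the fluctuations and the collisional correction of order $1/N$.
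\end{abstract}

\keywords{Point vortices, mean-field limit, quasi-stationary states, Arnold stability, Lenard--Balescu correction.}
\subjclass[2020]{76B47, 35Q31, 82C22}

\maketitle

\section{Introduction}

Let $D\subset\R^2$ be a bounded, simply connected domain with smooth boundary. We consider $N$ point vortices of circulation $1/N$, which move according to
\begin{equation}\label{eq:pv}
\dot x_i=v(x_i)+\frac1N\sum_{j\ne i}K(x_i,x_j)+\frac1{2N}\nabla^\perp r(x_i),\qquad 1\le i\le N.
\end{equation}
Here $K=\nabla_x^\perp G$, where $G$ is the Dirichlet Green function of $\Delta$, and $r$ is the regular part of $G$ on the diagonal. The field $v\in C^\infty(\bar D;\R^2)$ is divergence-free and tangent to $\partial D$; the classical model \cite{Ons,MP} has $v=0$. With $K\rho:=\int_DK(\cdot,y)\rho(y)\dif y$, the mean-field equation is
\begin{equation}\label{eq:euler}
\partial_t\rho+(v+K\rho)\cdot\nabla\rho=0.
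\end{equation}
For $v=0$ this is the Euler equation. Throughout, $\rho$ is a \emph{steady} probability density such that
\begin{equation}\label{eq:steady}
\rho\in C^\infty(\bar D),\qquad \min_{\bar D}\rho>0,\qquad \rho|_{\partial D}\text{ is constant},\qquad u\cdot\nabla\rho=0\quad\text{for }u:=v+K\rho,
\end{equation}
and the initial positions $x_i(0)$ are independent with density $\rho$. The question is how long the empirical measure $\mu_t:=N^{-1}\sum_i\delta_{x_i(t)}$ stays close to $\rho$.

This paper establishes the following results.
\begin{enumerate}[$\bullet$]
\item A conditional error bound for every steady state \eqref{eq:steady}. If $M(T)$ bounds the linearized flow in $L^2$ on $[0,T]$, then the mean-field limit holds on $[0,T]$ whenever $TM(T)\le N^a$, where $a>0$ is an absolute constant. Under the same condition we determine the fluctuations and the drift of order $1/N$ (Theorem~\ref{thm:main}).
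\item A polynomial lower bound on the lifetime of Arnold stable flows (Corollary~\ref{cor:arnold}). More generally, we characterize the steady states for which the error stays close to the sampling error for polynomially long times (Theorem~\ref{thm:iff}).
\end{enumerate}
We are not aware of an earlier result of this kind for unregularized vortices, apart from states that are controlled by the exact invariants of \eqref{eq:pv}, such as thermal equilibria. Our exponent $a$ is very small, and we do not reach the relaxation times of order $N$ or more that kinetic theory predicts \cite{Ch1,Ch2}.

On bounded time intervals, and in the absence of boundaries, the mean-field limit is well understood. Convergence was shown in \cite{GHL,Sch}. Quantitative estimates follow from the relative entropy method \cite{JW} and from the modulated energy method \cite{Ser,Ros}, and Gaussian fluctuations are studied in \cite{WZZ}. The constants in the quantitative estimates grow at least exponentially in time, which restricts them to $t\le c\log N$. Some stability is needed to go further; see \cite{HN} for the Vlasov setting.

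Longer times have been reached for \emph{smooth} interactions. The closest work is that of Caglioti and Rousset \cite{CR1,CR2}, who obtained time scales $N^\beta$ near classes of stable states for Vlasov particles and for vortex blobs. Duerinckx and Saint-Raymond \cite{DSR} derived the Lenard--Balescu correction on a short polynomial time scale. Duerinckx and Jabin \cite{DJ} did so for a tagged particle in a vortex-type system with smooth kernel at thermal equilibrium, for $t\ll N^{1/20}$, and they point out that their analysis does not extend to the Biot--Savart kernel. Arnold's nonlinear stability theorem \cite{Arn} cannot be applied to \eqref{eq:pv} directly, because it rests on Casimir functionals, which are not defined on sums of Dirac masses.

Our proof uses Liouville's theorem in the form underlying the relative entropy method \cite{Yau,JW}, but avoids Gronwall's inequality. The entropy production is a quadratic form in $\mu_t-\rho$ with a compact kernel. Up to a small error it therefore depends only on finitely many smooth observables. We estimate these by duality with the linearized equation, as in \emph{a posteriori} error analysis with stability factors \cite{Est}, and close the estimate by a continuation argument of the type used for conditional error bounds in \cite{KNS,KMW}. Near a saddle point of $u$ the exact dual solutions have exponentially large derivatives, so we replace them by approximate ones with a small residual.

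\subsection*{Outline} Section~2 contains the weak form of \eqref{eq:pv} and the linearized problem. The approximate dual solutions are constructed in Section~3. Section~4 proves the conditional bound, and Section~5 applies it to stable flows. Section~6 lists what remains open.

\subsection*{Notation} We write $(\xi_1,\xi_2)^\perp=(-\xi_2,\xi_1)$, $\ip f\mu=\int f\dif\mu$, and
\[
X_t:=(x_1(t),\dots,x_N(t)),\qquad \nu_t:=\mu_t-\rho\dif x,\qquad V:=-\log\rho.
\]
A hat denotes centering with respect to $\rho$. Thus $\widehat f=f-\ip f\rho$, and a kernel $\widehat k(x,y)$ is centered in each variable. We set $\Cov(f,g):=\int_D\widehat f\,\widehat g\,\rho\dif x$ and
\[
Q_t[k]:=\frac1N\sum_{i\ne j}\widehat k(x_i(t),x_j(t)).
\]
Lebesgue norms are denoted by $\|\cdot\|_p$, and $\pn Yp:=(\E|Y|^p)^{1/p}$ for a random variable $Y$. Unless stated otherwise, the constants $c,C>0$ depend only on $D$, $v$ and $\rho$.

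\section{Point Vortex Dynamics}

\subsection{Weak Formulation}

Let $\chi$ map $D$ conformally onto the unit disc. It extends to a smooth diffeomorphism of the closures. The conformal radius $d:=(1-|\chi|^2)/|\chi'|$ is smooth on $\bar D$ and comparable to the distance from $\partial D$, and
\begin{equation}\label{eq:green}
G=-\frac{\log(1+\Theta)}{4\pi},\qquad
\Theta(x,y):=\frac{d(x)|\chi'(x)|\,d(y)|\chi'(y)|}{|\chi(x)-\chi(y)|^2},\qquad r=-\frac{\log d}{2\pi}.
\end{equation}
For $v=0$ the next lemma is contained in \cite{Don}. We include the short proof for equal circulations.

\begin{lemma}
For almost every initial configuration the solution of \eqref{eq:pv} is global, and the flow preserves Lebesgue measure on $D^N$.
\end{lemma}
\begin{proof}
Write $v=\nabla^\perp\psi_v$. The system has the Hamiltonian
\[
\frac1{2N}\sum_{i\ne j}G(x_i,x_j)+\frac1{2N}\sum_ir(x_i)+\sum_i\psi_v(x_i),
\]
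so its local flow preserves measure. We have $|v\cdot\nabla d|\le Cd$ and $\nabla^\perp r\cdot\nabla d=0$. Moreover, $|\nabla^\perp d(x)\cdot\nabla_x\log\Theta|\le C/|x-y|$, whence
\[
|K(x,y)\cdot\nabla d(x)|\le C\frac{\min\{1,\Theta\}}{|x-y|}\le C\frac{d(x)^{1/4}}{|x-y|^{3/2}}.
\]
The derivative of $\sum_i\log d(x_i)$ along the flow therefore belongs to $L^1(D^N)$. By Fubini's theorem, almost every solution stays away from $\partial D$ on bounded subsets of its existence interval. Since $G\le0$, conservation of the Hamiltonian then excludes collisions.
\end{proof}

Call $\varphi\in C^2(\bar D)$ \emph{admissible} if it is constant on $\partial D$. As in \cite{Sch}, and \cite{ILN} for bounded domains, we use the symmetrized kernel
\[
H_\varphi(x,y):=\tfrac12\big(K(x,y)\cdot\nabla\varphi(x)+K(y,x)\cdot\nabla\varphi(y)\big).
\]
Since $\int_DK(x,y)\cdot\nabla f(x)\dif x=0$ for all $f\in C^1(\bar D)$, we may also define
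\begin{equation}\label{eq:B}
\B\varphi(y):=\int_DK(x,y)\cdot\nabla\varphi(x)\rho(x)\dif x=\int_DK(x,y)\cdot\nabla V(x)\varphi(x)\rho(x)\dif x,
\end{equation}
and $\A\varphi:=u\cdot\nabla\varphi+\B\varphi$.

\begin{lemma}\label{lm:weak}
For every admissible $\varphi$ there is a function $m_\varphi$ such that
\begin{equation}\label{eq:weak}
N\frac{\dif}{\dif t}\ip\varphi{\mu_t}=N\ip{\A\varphi}{\nu_t}+Q_t[H_\varphi]+\ip{m_\varphi}{\mu_t},
\qquad \|H_\varphi\|_\infty+\|m_\varphi\|_\infty\le C\|\varphi\|_{C^2}.
\end{equation}
If $g$ is a smooth function of $\rho$, for instance $g=V$, then $\A g=0$ and $\ip{m_g}\rho=0$.
\end{lemma}
\begin{proof}
Let $\|\varphi\|_{C^2}\le1$. The field $w=\nabla^\perp\varphi$ is Lipschitz and tangent to $\partial D$, so $|w\cdot\nabla d|\le Cd$. This bounds $\nabla^\perp r\cdot\nabla\varphi$. The function $w\cdot\nabla\chi$ is Lipschitz and $|\chi(x)-\chi(y)|\ge c|x-y|$, so \eqref{eq:green} gives
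\[
|H_\varphi(x,y)|\le C\,|(w(x)\cdot\nabla_x+w(y)\cdot\nabla_y)\log\Theta|\le C.
\]
Put $\ell:=\int_DH_\varphi(\cdot,y)\rho(y)\dif y=\frac12(K\rho\cdot\nabla\varphi+\B\varphi)$ and $\ell_0:=\ip\ell\rho=\ip{K\rho\cdot\nabla\varphi}\rho$. Then $H_\varphi(x,y)=\widehat H_\varphi(x,y)+\ell(x)+\ell(y)-\ell_0$, and \eqref{eq:pv} yields
\[
N\frac{\dif}{\dif t}\ip\varphi{\mu_t}=N\ip{v\cdot\nabla\varphi}{\mu_t}+Q_t[H_\varphi]+(N-1)\ip{2\ell-\ell_0}{\mu_t}+\tfrac12\ip{\nabla^\perp r\cdot\nabla\varphi}{\mu_t}.
\]
Since $\ip{u\cdot\nabla\varphi}\rho=0$, this is \eqref{eq:weak} with $m_\varphi=\frac12\nabla^\perp r\cdot\nabla\varphi-2\ell+\ell_0$.

If $g$ is a function of $\rho$, then $u\cdot\nabla g=0$ and $\rho\nabla g$ is a gradient. Hence $\B g=0$ and $\ell_0=0$. Finally, $\nabla^\perp r$ is divergence-free and tangent to the level curves of $d$. Integrating over $\{d>\delta\}$ and letting $\delta\to0$ gives $\ip{\nabla^\perp r\cdot\nabla g}\rho=0$.
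\end{proof}

\subsection{The Linearized Problem}

The linearization of \eqref{eq:euler} at $\rho$ reads
\begin{equation}\label{eq:lin}
\partial_t\omega+u\cdot\nabla\omega+K\omega\cdot\nabla\rho=0.
\end{equation}
It is a bounded perturbation of a transport equation and defines a group $S(t)$ on $L^2(D)$. We introduce the \emph{stability factor}
\[
M(T):=\sup_{0\le t\le T}\|S(t)\|_{L^2\to L^2}\ge1.
\]
The adjoint group $W(t):=S(t)^*$ has the generator $\A$. By \eqref{eq:B}, $\B\varphi$ solves a Dirichlet problem with right-hand side $-\operatorname{div}(\varphi\nabla^\perp\rho)$. Hence the maps
\begin{equation}\label{eq:smooth}
\B:L^2\to H^1_0\subset L^4,\qquad \B:L^4\to W^{1,4}_0\subset C^{1/2}
\end{equation}
are bounded. Transport by $u$ preserves $\rho\dif x$, and $\B1=0$. Thus \eqref{eq:B} also gives, for $f,\tilde f\in C^1(\bar D)$,
\begin{equation}\label{eq:cov}
\frac{\dif}{\dif t}\Cov(W(t)f,W(t)\tilde f)=2\iint\widehat H_V\,\big(W(t)f\otimes W(t)\tilde f\big)\,(\rho\otimes\rho)\dif x\dif y.
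\end{equation}
Accordingly, we define
\begin{equation}\label{eq:pair}
\gamma_t:=2\int_0^t\big(S(s)\otimes S(s)\big)\big[(\rho\otimes\rho)\widehat H_V\big]\dif s,\qquad\text{so that}\qquad\|\gamma_t\|_2\le CtM(t)^2.
\end{equation}
The function $\gamma_t/N$ is the pair correlation that one obtains formally by truncating the BBGKY hierarchy at order $1/N$, with collective effects retained; cf.~\cite{Ch1,Ch2,DSR}.

\section{Approximate Dual Solutions}

From now on $T\ge1$ and $P:=TM(T)$. Formula \eqref{eq:weak} requires two derivatives of the test function. We therefore approximate $W(t)f$ by admissible functions whose derivatives are polynomially bounded in $P$.

\subsection{Regularity of the Flow}

By extending its stream function, we regard $u$ as a smooth, compactly supported, divergence-free field on $\R^2$. Its flow $\Phi_t$ preserves area and leaves $D$ invariant. Autonomous planar flows are known to stretch slowly outside small sets \cite{BM,BCM}. We need a version with polynomial constants and no hypothesis on the zeros of $u$.

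\begin{lemma}\label{lm:flow}
For $0\le t\le T$ and $|h|\le1$,
\[
\int_D|\Phi_t(x+h)-\Phi_t(x)|\dif x\le CT|h|^{1/16}.
\]
\end{lemma}
\begin{proof}
Let $\delta:=|h|^{1/16}>0$. The integrand is bounded, so we may assume that $T\delta$ is smaller than a fixed small constant.

The set $E:=\{|u|\le\delta^3,\ |\nabla u|\ge\delta\}$ has area at most $C\delta$. Indeed, cover the support of $u$ by $C\delta^{-2}$ squares of side $c\delta$. On a square that meets $E$, some derivative satisfies $|\partial_ju_i|\ge\delta/4$ throughout. Each segment in the $j$th direction then meets $\{|u_i|\le\delta^3\}$ in length at most $8\delta^2$, which proves the claim. It follows that the points $x$ whose orbit spends more than one unit of time in $E$ during $[0,T]$ form a set of area at most $CT\delta$. Fix $x$ outside this set.

We claim that the propagator of $\dot\xi=\nabla u(\Phi_t(x))\xi$ between any two times in $[0,T]$ has norm at most $\Gamma:=CT\delta^{-6}$. On a time interval on which $|u(\Phi_t(x))|\le\delta^3$, we have
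\[
\int|\nabla u(\Phi_t(x))|\dif t\le T\delta+\|\nabla u\|_\infty\le C_0.
\]
The vector $u(\Phi_t(x))$ solves the equation for $\xi$. Hence, along the orbit, either $|u|\le\delta^3$ on all of $[0,T]$, or $|u|\ge\mathrm e^{-C_0}\delta^3$ on all of $[0,T]$. In the first case the propagator is bounded by $\mathrm e^{C_0}$. In the second case write $\xi=\alpha u+\kappa n$ with $n=u^\perp/|u|^2$. The Wronskian $\kappa=u^\perp\cdot\xi$ is constant because $\operatorname{div}u=0$. Thus $\dot\alpha u=\kappa(\nabla u\,n-\dot n)$ and $|\dot\alpha|\le C|\kappa||u|^{-2}$, and the claim follows.

By variation of constants, $e(t):=\Phi_t(x+h)-\Phi_t(x)$ satisfies
\[
|e(t)|\le\Gamma|h|+C\Gamma\int_0^t|e(s)|^2\dif s.
\]
The number $T\Gamma^2|h|=CT^3\delta^4$ is small. So the bound $|e|\le2\Gamma|h|$ on $[0,t]$ implies the same bound with strict inequality, and by continuity it holds on $[0,T]$. Since $\Gamma|h|\le CT\delta$, the proof is complete.
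\end{proof}

\subsection{Residual Bound}

\begin{proposition}\label{pr:dual}
Let $\|f\|_{C^1}\le1$ and $\varphi(t):=W(t)f$. For $0<\varepsilon\le1$ there is $\varphi_\varepsilon\in C^1([0,T];C^2(\bar D))$, vanishing near $\partial D$, whose residual $R_\varepsilon:=\partial_t\varphi_\varepsilon-\A\varphi_\varepsilon$ satisfies, uniformly on $[0,T]$,
\begin{align*}
\|\varphi-\varphi_\varepsilon\|_2+\|R_\varepsilon\|_2&\le CP^3\varepsilon^{1/32},\\
\|\varphi\|_\infty+\|\varphi_\varepsilon\|_\infty+\|R_\varepsilon\|_\infty+\varepsilon^2\|\varphi_\varepsilon\|_{C^2}&\le CP^2.
\end{align*}
\end{proposition}
\begin{proof}
We start from $\|\varphi\|_2\le CM(T)$ and Duhamel's formula
\[
\varphi(t)=f\circ\Phi_t+\int_0^t(\B\varphi(s))\circ\Phi_{t-s}\dif s.
\]
With \eqref{eq:smooth} this gives, in turn, $\|\varphi\|_4\le CP$, $\|\B\varphi\|_{C^{1/2}}\le CP$ and $\|\varphi\|_\infty\le CP^2$. Extend scalar functions on $D$ by zero, and set
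\[
[g]:=\sup_{0<|h|\le1}|h|^{-1/32}\|g(\cdot+h)-g\|_{L^2(\R^2)}.
\]
Lemma~\ref{lm:flow} shows that $[g\circ\Phi_t]\le CT\|g\|_{C^{1/2}(\bar D)}$, since the set where exactly one of $x$, $x+h$ lies in $D$ has area $O(|h|)$. Hence $[\varphi(t)]\le CP^3$.

Let $\zeta=\zeta_0(d/\varepsilon)$, where the fixed smooth function $\zeta_0$ takes values in $[0,1]$ and is chosen so that $\zeta=0$ within distance $2\varepsilon$ of $\partial D$ and $\zeta=1$ beyond distance $C\varepsilon$. Since $|u\cdot\nabla d|\le Cd$, the function $u\cdot\nabla\zeta$ is bounded by $C$. Its support has area at most $C\varepsilon$. The product $w:=\zeta\varphi$ satisfies $\|w-\varphi\|_2\le CP^2\varepsilon^{1/2}$ and, in the sense of distributions on $\R^2$,
\[
\partial_tw=u\cdot\nabla w+\zeta\B\varphi-(u\cdot\nabla\zeta)\varphi.
\]
Set $\varphi_\varepsilon:=\eta_\varepsilon*w$, where $\eta_\varepsilon$ is a standard mollifier supported in $|h|\le\varepsilon$. We have
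\begin{equation}\label{eq:modulus}
\|w(\cdot-h)-w\|_2\le CP^3\varepsilon^{1/32}\qquad\text{for }|h|\le\varepsilon,
\end{equation}
and the bounds on $\varphi_\varepsilon$ and $\varphi-\varphi_\varepsilon$ follow. The residual is
\[
R_\varepsilon=\big(\eta_\varepsilon*(u\cdot\nabla w)-u\cdot\nabla\varphi_\varepsilon\big)-\eta_\varepsilon*\big((u\cdot\nabla\zeta)\varphi\big)+\big(\eta_\varepsilon*(\zeta\B\varphi)-\B\varphi\big)+\B(\varphi-\varphi_\varepsilon).
\]
The first term is the commutator of \cite{DL}. Because $\operatorname{div}u=0$, it equals
\[
\int_{\R^2}\big(u(x-h)-u(x)\big)\cdot\nabla\eta_\varepsilon(h)\,\big(w(x-h)-w(x)\big)\dif h,
\]
and \eqref{eq:modulus} bounds its $L^2$ norm by $CP^3\varepsilon^{1/32}$. The second and third terms have $L^2$ norm at most $CP^2\varepsilon^{1/2}$, and the fourth is controlled by \eqref{eq:smooth}. All four terms are bounded pointwise by $CP^2$.
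\end{proof}

\section{Error Analysis}

Set $a:=10^{-5}$. In this section $N$ is large, and $p$ is a parameter with
\begin{equation}\label{eq:p}
\max\{8,P^2\}\le p\le N^{3a}.
\end{equation}
No constant depends on $p$, which will be chosen in Section~\ref{sc:cont}.

\subsection{Preliminary Error Bounds}

We use two moment inequalities for independent samples. For bounded $f$ and $k$, and $2<q\le N$,
\begin{align}
\pn{\sqrt N\ip f{\nu_0}}q&\le C\big(q^{1/2}\|f\|_2+qN^{-1/2}\|f\|_\infty\big),\label{eq:M1}\\
\pn{Q_0[k]}q&\le C\big(q\|k\|_2+q^{3/2}N^{-1/2}\|k\|_\infty\big).\label{eq:M2}
\end{align}
These follow from the cases $m=1,2$ of \cite[Proposition~2.4]{GLZ}, combined for \eqref{eq:M2} with the decoupling inequality of \cite{dlPM}.

To carry them over to later times, let
\[
Z(t):=N\ip V{\mu_t-\mu_0},\qquad \tau:=\sup\{t\in[0,T]:\,Z\le p\text{ on }[0,t]\}.
\]
By definition, $\rho^{\otimes N}(X_0)=\mathrm e^{Z(t)}\rho^{\otimes N}(X_t)$. Since the flow preserves Lebesgue measure, every Borel function $F$ on $D^N$ satisfies $\E[\one|F(X_t)|^p]\le\mathrm e^p\,\E|F(X_0)|^p$. In other words,
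\begin{equation}\label{eq:transfer}
\pn{\one F(X_t)}p\le\mathrm e\,\pn{F(X_0)}p.
\end{equation}
Thus \eqref{eq:M1} and \eqref{eq:M2} with $q=p$ remain valid up to time $\tau$. Applied directly to \eqref{eq:weak}, they only show that $\dot Z$ is of size $p$, which corresponds to exponential growth. We shall use them instead for terms that carry an additional small factor.

\begin{proposition}\label{pr:linear}
For $f\in C^1(\bar D)$ and $0\le t\le T$,
\[
\pn{\one\sqrt N\big(\ip f{\nu_t}-\ip{W(t)f}{\nu_0}\big)}p\le Cp^3N^{-1/130}\|f\|_{C^1}.
\]
\end{proposition}
\begin{proof}
Let $\|f\|_{C^1}\le1$, and take $\varphi$, $\varphi_\varepsilon$ and $R_\varepsilon$ from Proposition~\ref{pr:dual}. Differentiating $s\mapsto\ip{\varphi_\varepsilon(t-s)}{\nu_s}$ by means of \eqref{eq:weak}, we obtain the error representation
\begin{align*}
\ip f{\nu_t}-\ip{\varphi(t)}{\nu_0}
&=\ip{f-\varphi_\varepsilon(0)}{\nu_t}+\ip{\varphi_\varepsilon(t)-\varphi(t)}{\nu_0}-\int_0^t\ip{R_\varepsilon(t-s)}{\nu_s}\dif s\\
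&\quad+\frac1N\int_0^t\Big(Q_s[H_{\varphi_\varepsilon(t-s)}]+\ip{m_{\varphi_\varepsilon(t-s)}}{\mu_s}\Big)\dif s.
\end{align*}
All test functions here are deterministic, and $t\le\tau$ implies $s\le\tau$. We multiply by $\sqrt N\,\one$ and apply Minkowski's inequality and \eqref{eq:M1}--\eqref{eq:transfer}. The resulting bound is
\[
C\big(P^4p^{1/2}\varepsilon^{1/32}+P^3p\,\varepsilon^{-2}N^{-1/2}\big).
\]
It remains to choose $\varepsilon=N^{-16/65}$ and to recall that $P^2\le p$.
\end{proof}

We now pass from linear to quadratic observables.

\begin{proposition}\label{pr:quadratic}
Let $g$ be a smooth function of $\rho$. There are random variables $Y_t$, $0\le t\le T$, with $\E Y_t=0$ and $\pn{Y_t}q\le C_gqM(T)^2$ for $2<q\le p$, such that
\[
\pn{\one\big(Q_t[H_g]-Y_t-\beta_g(t)\big)}{p/2}\le C_gN^{-2a},\qquad\text{where}\quad\beta_g(t):=\iint H_g\gamma_t\dif x\dif y.
\]
\end{proposition}
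\begin{proof}
In this proof the constants may depend on $g$. We first approximate $H_g$ by a kernel of finite rank. Extend it by zero to $\R^4$. It is bounded, and \eqref{eq:green} gives $|\nabla H_g|\le C\delta^{-2}$ outside the $\delta$-neighborhood of the diagonal of $D\times D$ and of $\partial(D\times D)$. This neighborhood has measure $O(\delta)$. Taking $\delta=|h|^{2/5}$, we find
\[
\|H_g(\cdot+h)-H_g\|_2\le C\big(\delta^{1/2}+|h|\delta^{-2}\big)\le C|h|^{1/5}
\]
for small $h\in\R^4$; the final bound is trivial for other $h$. Let $k$ be the Fej\'er mean of $H_g$, of order $n$ in each variable, on a fixed cube containing $\bar D\times\bar D$ in its interior. Then
\[
\|k\|_\infty\le C,\qquad\|H_g-k\|_2\le Cn^{-1/5},\qquad k=\sum_{l\le Cn^4}f_l\otimes\tilde f_l,
\]
where $f_l$ and $\tilde f_l$ are real trigonometric functions of $C^1$ norm at most $Cn$. We choose $n:=\lceil N^{1/806}\rceil$. By \eqref{eq:M2} and \eqref{eq:transfer},
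\begin{equation}\label{eq:tail}
\pn{\one Q_t[H_g-k]}p\le Cpn^{-1/5}.
\end{equation}

Consider one product $f\otimes\tilde f$ in $k$, and put $\varphi=W(t)f$, $\tilde\varphi=W(t)\tilde f$. Restoring the terms $i=j$ in the definition of $Q$, we get
\begin{align*}
Q_t[f\otimes\tilde f]&=N\ip f{\nu_t}\ip{\tilde f}{\nu_t}-\Cov(f,\tilde f)-\ip{\widehat f\,\widehat{\tilde f}}{\nu_t},\\
Q_0[\varphi\otimes\tilde\varphi]&=N\ip\varphi{\nu_0}\ip{\tilde\varphi}{\nu_0}-\Cov(\varphi,\tilde\varphi)-\ip{\widehat\varphi\,\widehat{\tilde\varphi}}{\nu_0}.
\end{align*}
We compare these on the event $\{t\le\tau\}$. Proposition~\ref{pr:dual} gives $\|\varphi\|_\infty+\|\tilde\varphi\|_\infty\le Cnp$. By \eqref{eq:M1} and \eqref{eq:transfer}, the last term in each line has $(p)$-norm at most $Cn^2p^3N^{-1/2}$. For the same reason, $\sqrt N\ip f{\nu_t}$ and the three analogous factors have $(p)$-norm at most $Cnp^2$. Proposition~\ref{pr:linear} and H\"older's inequality then bound the $(p/2)$-norm of the difference of the first terms by $Cn^2p^5N^{-1/130}$. Finally, by \eqref{eq:cov} and \eqref{eq:pair},
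\[
\Cov(\varphi,\tilde\varphi)-\Cov(f,\tilde f)=\iint(f\otimes\tilde f)\gamma_t\dif x\dif y.
\]
Let $k_t:=(W(t)\otimes W(t))k$ and $Y_t:=Q_0[k_t]$. Summation over $l$ gives
\begin{equation}\label{eq:finite}
\Big\|\one\Big(Q_t[k]-Y_t-\iint k\gamma_t\dif x\dif y\Big)\Big\|_{(p/2)}\le Cn^6p^5N^{-1/130}.
\end{equation}
Replacing $k$ by $H_g$ in the integral changes it by at most $Cpn^{-1/5}$, again by \eqref{eq:pair}. Together with \eqref{eq:tail} and \eqref{eq:finite}, the total error is at most $Cp^5N^{-1/4030}$. By \eqref{eq:p} this is at most $CN^{-2a}$.

The variable $Y_t$ has mean zero because the initial positions are independent. Moreover, $\|k_t\|_2\le CM(T)^2$ and $\|k_t\|_\infty\le Cn^6p^2\le CN^{1/4}$, so its moment bound follows from \eqref{eq:M2}.
\end{proof}

\subsection{Continuation Argument}\label{sc:cont}

The bound on $Y_t$ in Proposition~\ref{pr:quadratic} does not involve $p$. This allows us to choose $p$ so that $\tau=T$ with high probability, and leads to the main result. We denote the density of $X_t$ by $F_N(t)$.

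\begin{theorem}\label{thm:main}
There is an absolute constant $a>0$ with the following property. For every steady state \eqref{eq:steady} there are $C$ and $N_0$ such that, if $N\ge N_0$, $T\ge1$ and
\begin{equation}\label{eq:cond}
T\,M(T)\le N^a,
\end{equation}
then the following statements hold.
\begin{enumerate}[\rm(i)]
\item For every admissible $f$, with probability at least $1-N^{-7}$,
\[
\sup_{0\le t\le T}|\ip f{\nu_t}|\le CM(T)\|f\|_{C^2}\sqrt{\frac{\log N}N}.
\]
\item For every $f\in C^1(\bar D)$ and $t\le T$,
\[
\pn{\sqrt N\ip f{\nu_t}-\sqrt N\ip{W(t)f}{\nu_0}}2\le N^{-a}\|f\|_{C^1}.
\]
\item For every smooth function $g$ of $\rho$ and $t\le T$,
\[
\Big|N\frac{\dif}{\dif t}\E\ip g{\mu_t}-\iint H_g\gamma_t\dif x\dif y\Big|\le C_gN^{-2a}.
\]
\item For $t\le T$,
\[
\int_{D^N}F_N(t)\log\frac{F_N(t)}{\rho^{\otimes N}}\le C\big(t^2M(t)^2+N^{-a}\big).
\]
\end{enumerate}
\end{theorem}
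\begin{proof}
Let $q:=10\log N$, and let $p\ge2q$ satisfy \eqref{eq:p}. By Lemma~\ref{lm:weak},
\[
\dot Z(t)=Q_t[H_V]+\ip{m_V}{\mu_t}.
\]
Proposition~\ref{pr:quadratic} and \eqref{eq:pair} therefore give
\[
\pn{Z(\tau)}q\le\int_0^T\pn{\one\dot Z(t)}q\dif t\le CT\big(qM(T)^2+TM(T)^2+1\big)\le C_1P^2q,
\]
where $C_1\ge1$ does not depend on $p$. We now fix $p:=\mathrm eC_1P^2q$. By \eqref{eq:cond}, this choice satisfies \eqref{eq:p} for large $N$. Since $Z$ is continuous and $Z(0)=0$, the inequality $\tau<T$ forces $Z(\tau)=p$. Markov's inequality yields
\begin{equation}\label{eq:exit}
\mathbb P(\tau<T)\le\mathrm e^{-q}=N^{-10}.
\end{equation}

For (i), we combine Proposition~\ref{pr:linear} with \eqref{eq:M1} applied to $W(t)f$, and obtain
\[
\pn{\one\sqrt N\ip f{\nu_t}}q\le CM(T)q^{1/2}\|f\|_{C^1}.
\]
We apply Markov's inequality at the at most $N^2$ multiples of $1/N$ in $[0,T]$ and use \eqref{eq:exit}. Between these times, $\ip f{\nu_t}$ changes by at most $C\|f\|_{C^2}/N$ because of \eqref{eq:weak}.

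The random variable in (ii) is bounded by $CP^2\sqrt N\|f\|_{C^1}$. Hence (ii) follows from Proposition~\ref{pr:linear} and \eqref{eq:exit}.

For (iii), Lemma~\ref{lm:weak} gives
\[
N\frac{\dif}{\dif t}\E\ip g{\mu_t}-\beta_g(t)=\E\big[Q_t[H_g]-Y_t-\beta_g(t)\big]+\E\ip{m_g}{\nu_t}.
\]
The event $\{t\le\tau\}$ contributes at most $C_gN^{-2a}$, by Proposition~\ref{pr:quadratic}, \eqref{eq:M1} and \eqref{eq:transfer}. Both integrands have $(2)$-norm at most $C_gN$, so the complement contributes at most $C_gN^{-4}$.

Finally, $F_N(t,X_t)=\rho^{\otimes N}(X_0)$, so the left-hand side of (iv) equals $\E Z(t)$. Integrating (iii) with $g=V$ and using \eqref{eq:pair} proves (iv).
\end{proof}

In (ii), the term $\sqrt N\ip{W(t)f}{\nu_0}$ is a normalized sum of independent centered variables. The fluctuations are thus the initial sampling noise, propagated by \eqref{eq:lin}. Statement (iii) gives the Lenard--Balescu collision term in its non-Markovian form, that is, before the limit $t\to\infty$ is taken in $\gamma_t$.

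\section{Stable Flows}

Condition \eqref{eq:cond} involves only the linear equation \eqref{eq:lin}. We first verify it for Arnold's flows and then show that a polynomial bound on $M$ is also necessary.

\subsection{Arnold Stable Flows}

Write $u=\nabla^\perp\psi$, and let $\lambda_1$ be the first Dirichlet eigenvalue of $-\Delta$ on $D$. Following \cite{Arn}, we call $\rho$ \emph{Arnold stable} if $\psi=\Psi(\rho)$ for a smooth function $\Psi$ that satisfies
\begin{equation}\label{eq:arnold}
\Psi'>0\quad\text{on }\rho(\bar D)\qquad\text{or}\qquad\Psi'<-1/\lambda_1\quad\text{on }\rho(\bar D).
\end{equation}

\begin{corollary}\label{cor:arnold}
Let $\rho$ satisfy \eqref{eq:steady} and be Arnold stable. Then, for large $N$, Theorem~\ref{thm:main} applies with $T=cN^a$ and $M(T)\le C$. In particular, the density $F_{N,j}(t)$ of any $j$ vortices satisfies
\[
\|F_{N,j}(t)-\rho^{\otimes j}\|_{L^1(D^j)}\le C(1+t)\sqrt{j/N},\qquad 0\le t\le cN^a.
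\]
\end{corollary}
\begin{proof}
Let $\omega$ be a smooth solution of \eqref{eq:lin}, and put $G\omega:=\int_DG(\cdot,y)\omega(y)\dif y$. The two quantities $\int_D\Psi'(\rho)\omega^2\dif x$ and $\int_D\omega\,G\omega\dif x$ both have the time derivative $2\int_D\omega\,u\cdot\nabla G\omega\dif x$. Their difference is therefore conserved. Since
\[
0\le-\int_D\omega\,G\omega\dif x\le\lambda_1^{-1}\|\omega\|_2^2,
\]
condition \eqref{eq:arnold} makes the modulus of this difference comparable to $\|\omega\|_2^2$. Hence $M$ is bounded.

The law $F_N(t)$ is symmetric, so the relative entropy of $F_{N,j}(t)$ is at most $2j/N$ times that of $F_N(t)$. The last assertion follows from Theorem~\ref{thm:main}(iv) and Pinsker's inequality.
\end{proof}

Such flows exist on every domain $D$, with $v=0$. Given a smooth function $F>0$ with $F'>0$, solve $\Delta\psi=F(\psi)$ with $\psi|_{\partial D}=0$, and divide $\psi$ and $F(\psi)$ by $\int_DF(\psi)\dif x$. The resulting density has the Boltzmann form $c\,\mathrm e^{\beta\psi}$ only if $F$ is an exponential on the range of $\psi$.

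Vorticities that change sign are included by means of a uniform background. If $v=-bK1$ with a constant $b$, then \eqref{eq:euler} is the Euler equation for $\rho-b$. Every smooth steady vorticity that is constant on $\partial D$ is a positive multiple of some $\rho-b$ with $\rho$ as in \eqref{eq:steady}.

\subsection{A Characterization}

Define the root mean square error
\[
\mathcal E_N(T):=\sup_{0\le t\le T}\ \sup_{\|f\|_{C^1}\le1}\pn{\ip f{\nu_t}}2.
\]

\begin{theorem}\label{thm:iff}
For a steady state \eqref{eq:steady}, the following are equivalent.
\begin{enumerate}[\rm(a)]
\item There are $C$ and $m$ such that $M(T)\le C(1+T)^m$ for all $T\ge0$.
\item For every $\theta>0$ there is $b>0$ such that $\mathcal E_N(N^b)\le N^{-1/2+\theta}$ for all large $N$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\sigma(T)$ be the supremum of $\Cov(W(t)f,W(t)f)^{1/2}$ over $0\le t\le T$ and $\|f\|_{C^1}\le1$. By Theorem~\ref{thm:main}(ii),
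\begin{equation}\label{eq:two}
\big|\sqrt N\,\mathcal E_N(T)-\sigma(T)\big|\le1\qquad\text{whenever \eqref{eq:cond} holds.}
\end{equation}
Since $\sigma\le CM$, this shows that (a) implies (b).

For the converse, we first prove that
\begin{equation}\label{eq:Msigma}
M(T)\le CT^3(1+\sigma(T)),\qquad T\ge1.
\end{equation}
For $\varphi=W(t)f$ we have $\frac{\dif}{\dif t}\ip\varphi\rho=\ip{\B\widehat\varphi}\rho$. Hence $\|W(t)f\|_2\le CT(1+\sigma(T))\|f\|_{C^1}$ for $t\le T$. Now let $\|f\|_2\le1$, and write
\[
W(t)f=f\circ\Phi_t+\int_0^tW(t-s)\B(f\circ\Phi_s)\dif s.
\]
By \eqref{eq:smooth}, $\B(f\circ\Phi_s)$ is bounded in $H_0^1$. Mollification at a scale $\delta\le1$ splits it into a part of $C^1$ norm at most $C/\delta$ and a part of $L^2$ norm at most $C\delta$. Consequently,
\[
M(T)\le1+CT^2\delta^{-1}(1+\sigma(T))+CT\delta M(T),
\]
and the choice $\delta=c/T$ gives \eqref{eq:Msigma}.

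Assume (b) with $\theta=a/2$. We may take $b\le a/16$. Let $T_N$ be the largest integer that satisfies \eqref{eq:cond}. Since $M(T+1)\le M(1)M(T)$, we have $T_NM(T_N)\ge cN^a$. If $T_N\le N^b$, then \eqref{eq:two} and \eqref{eq:Msigma} give
\[
cN^a\le CT_N^4N^{a/2}\le CN^{3a/4},
\]
which fails for large $N$. Thus $T_N>N^b$, and so $M(N^b)\le N^a$ for all large $N$. As $M$ is nondecreasing, (a) follows.
\end{proof}

\section{Conclusions}

For point vortices sampled from a smooth positive steady flow, we have replaced the exponential constant in the mean-field limit by the stability factor of the linearized equation, under the condition \eqref{eq:cond}. This gives polynomial lifetimes for Arnold stable flows in smooth simply connected domains and characterizes the flows for which nearly optimal error bounds persist for polynomial times.

Three questions remain. The proof gives $a=10^{-5}$; we have not optimized this value, and the gap to the kinetic time scale is open. We have not computed the limit of the collision term in Theorem~\ref{thm:main}(iii) as $t\to\infty$, which requires finer spectral information on \eqref{eq:lin}. Finally, for unequal circulations the cancellation that makes $H_V$ bounded is in general lost, and a different treatment of close pairs is needed.

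\end{document}
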